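\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{ntt}[equation]{}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\X}{\mathcal{X}}
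\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\tC}{\widetilde{C}}

\title[Rost motives and Chow rings of classifying spaces]
{Rost motives and Chow rings of classifying spaces at torsion primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected complex reductive group and let $p$ be an odd prime whose square does not
divide the torsion index of $G$. We prove Totaro's conjecture on the Chow ring of $BG$ at $p$, and show
that the algebraic and the complex cobordism of $BG$ agree after $p$-completion. This covers
every simply connected simple group at every odd prime, except $\E_8$ at $3$. For $\F_4$ and $\E_7$ at $3$ and
for $\E_8$ at $5$ we identify the Chow ring with the kernel of $\beta P^1$ on the even integral cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Petrov and Semenov \cite{PS15} lifted the generalized Rost motive of a split semisimple group $G$ to an
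equivariant motive, expressed its Poincar\'e series through Kac's degrees, and related the
motives of types $\G_2$ and $\F_4$ to $B\SL_3$ and $B\Spin_9$. These motives live over
the classifying space $BG$, whose own Chow ring is much less understood. In this article we use Rost motives to determine it.

Totaro \cite{To99} constructed a homomorphism
\begin{equation}\label{cycle}
\CH^*(BG)\to \MU^*(BG)\otimes_{\MU^*}\zz
\end{equation}
and conjectured that it is bijective at a prime $p$ whenever the complex cobordism of $BG$ is concentrated in even degrees at $p$.
This evenness had been conjectured by Kono and Yagita \cite{KoY93}. Later Yagita \cite{Ya05} conjectured that
the algebraic cobordism of $BG$ coincides with $\MU^{2*}(BG)$.

For a connected group these statements are easy if $p$ does not divide the {\it torsion index} $t(G)$.
At the other primes the Chow ring has been computed one family at a time, mostly by stratifying a representation.
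This was done for the orthogonal groups \cite{To99,Fi12}, for $\G_2$ and small spin groups (see \cite{Ya05,Gui07}), and for $\PGL_p$ \cite{Vis07}.
For exceptional groups at odd primes the topological side was studied by Kameko and Yagita \cite{KY08}.
On the algebraic side there are partial results, mainly for $\F_4$ (see \cite{Ya19} and the references there).

We settle the first torsion case for all groups at once. Let $G$ be a connected complex reductive group and let $p$
be an odd prime such that {\it $p^2$ does not divide $t(G)$}. We prove the following (Theorem~\ref{main}).

$\bullet$ The $p$-completed complex cobordism of $BG$ is concentrated in even degrees.

$\bullet$ It coincides with the $p$-completed algebraic cobordism of $BG$.

$\bullet$ The homomorphism \eqref{cycle} is an isomorphism at $p$.

\medskip

In particular, this applies to all simply connected simple groups at all odd primes, with the single exception of $(\E_8,3)$.
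For $(\F_4,3)$, $(\E_7,3)$ and $(\E_8,5)$ the answer can be stated in ordinary cohomology (Theorem~\ref{exc}):
$$\CH^*(BG)\otimes\zz_{(p)}=\{z\in H^{2*}(BG,\zz_{(p)})\mid \beta P^1(z\bmod p)=0\}.$$
We do not treat the prime $2$ or the groups with $p^2\mid t(G)$.

The proof cuts $BG$ into a part where the universal torsor splits and a part where it does not.
The first part is the Nisnevich classifying space, whose description by a \v Cech scheme is used by Smirnov and Vishik \cite{SV14}.
It is built from powers of $G/B$, and there algebra and topology agree.
In Section~\ref{seckac} we use Kac's degrees to show that the second part is governed by a single symbol.
In Section~\ref{secanis} we show that on this part $G$ can be replaced by a {\it diagonalizable} subgroup $C$.
The reason is that the boundary of the relevant affine homogeneous space splits the symbol, so that this space behaves like a projective variety.
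Sections~\ref{secsymb} and~\ref{secdiag} reduce the problem for $C$ to one symbol over one field. There we apply the computation
which Merkurjev and Suslin \cite{MS10} derived from the Rost motive. The main theorems are proved in Sections~\ref{secmain} and~\ref{secexc}.

\section{Definitions and notation}

\begin{ntt}[Algebraic groups]
Throughout, $p$ is an odd prime, groups are defined over $\cc$, and all fields contain $\cc$.
A field is {\it $p$-special} if the degrees of its finite extensions are powers of $p$.
A {\it $p'$-cycle} is a zero-cycle of degree prime to $p$.

Let $G$ be a connected reductive group with a Borel subgroup $B$ and a maximal torus $T\subset B$.
We write ${}_\xi Y$ for the twist of a $G$-variety $Y$ by a $G$-torsor $\xi$ over a field.
We call $\xi$ {\it $p$-split} if ${}_\xi(G/B)$ has a $p'$-cycle.
We fix an embedding $G\subset\GL_m$ and call the generic fiber of $\GL_m\to\GL_m/G$ the {\it generic torsor}.

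The torsion index $t(G)$ is the index of the image of the characteristic map $\varphi\colon S(\widehat T)\to\CH(G/B)$ in the top degree.
By Grothendieck's theorem every ${}_\xi(G/B)$ has a zero-cycle of degree $t(G)$, and for the generic torsor $t(G)$ divides the degree of
every zero-cycle. The kernel of $\CH(BG)\to\CH(BT)$ is killed by $t(G)$. See \cite{Gr58,To05a,To05b}.
\end{ntt}

\begin{ntt}[Kac's degrees]
Put $\Ch=\CH\otimes\zz/p$. Let $G$ be semisimple of rank $l$, and let $e_1,\ldots,e_l$ be the degrees of its fundamental invariants.
By \cite{Kac85} (see also \cite[Section~5]{PS15}) the kernel $I_p$ of $\varphi$ modulo $p$ is generated by a regular sequence of
degrees $d_{1,p},\ldots,d_{l,p}$. The ring $\Ch(G)=\Ch(G/B)/(\varphi(\widehat T))$ has the form
$\zz/p[x_1,\ldots,x_r]/(x_j^{p^{k_j}})$ with $\deg x_j=d_j$ and $k_j\ge 1$, and
$$\prod_{i=1}^l\frac{1-t^{e_i}}{1-t^{d_{i,p}}}=\prod_{j=1}^r\frac{1-t^{d_jp^{k_j}}}{1-t^{d_j}}.$$
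Equivalently, there is an equality of multisets
\begin{equation}\label{multi}
\{e_i\}\sqcup\{d_j\}=\{d_{i,p}\}\sqcup\{d_jp^{k_j}\}.
\end{equation}
For the simply connected groups $(\F_4,3)$, $(\E_6,3)$ and $(\E_8,5)$ one has $r=1$, $d_1=p+1$ and $k_1=1$.
\end{ntt}

\begin{ntt}[Motivic spectra]\label{spectra}
For a motivic spectrum $A$ and a motivic space $Y$ we put
$$A^{[c],w}(Y)=A^{2w+c,w}(Y),\qquad A^{[c]}(Y)=\bigoplus_w A^{[c],w}(Y).$$
The cohomology of a pointed space is always reduced. For a module $A$ over the algebraic cobordism spectrum $\MGL$,
Thom isomorphisms and push-forwards preserve $c$.

Let $\LL$ be the Lazard ring. For a smooth quasi-projective variety $S$ one has $\MGL^{[c]}(S)=0$ for $c>0$.
The ring $\MGL^{[0]}(S)$ is the algebraic cobordism $\Omega^*(S)$, and $\Omega^*(S)\otimes_\LL\zz=\CH^*(S)$ \cite{LM07,Le09}.

Let $A$ be the quotient of $\MGL_{(p)}$ by a part of a system of polynomial generators of $\LL_{(p)}$,
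and let $R$ be the corresponding quotient ring. The slices of $A$ are $\Sigma^{2q,q}HR_q$, $q\ge 0$, and $A$ is the limit of its
slice tower. This follows from the Hopkins--Morel--Hoyois theorem, since the generators form a regular sequence \cite{Ho15,LT15}.
We denote the $p$-completions of $\MGL$ and $H\zz$ by $\MGL_p$ and $H\zz_p$.
\end{ntt}

\begin{ntt}[Classifying spaces]
Let $U_N$ be the variety of $m\times(m+N)$ matrices of rank $m$. For a closed subgroup $\Gamma\subset G$ the space $B\Gamma$ is the colimit
of the varieties $U_N/\Gamma$. This space and the associated Borel constructions do not depend on the choice of the approximations \cite{MV99,To99}.
Up to a vector bundle each map $U_N/\Gamma\to U_{N+1}/\Gamma$ is an open embedding, so it induces a surjection on $\Omega^*$ and on $\CH^*$.
The same holds for the Borel constructions of smooth varieties.

For a smooth morphism $X\to S$ let $\check C(X/S)$ be its \v Cech simplicial scheme, and let $\tC(X/S)$ be the cone of $\check C(X/S)_+\to S_+$.
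The space $X_+\wedge_S\tC(X/S)$ is contractible. We apply this to the flag bundles $(U_N\times G/B)/\Gamma\to U_N/\Gamma$
and denote the cones by $\tX_{\Gamma,N}$. In the colimit we get a cofiber sequence
\begin{equation}\label{cof}
(\X_\Gamma)_+\to B\Gamma_+\to\tX_\Gamma.
\end{equation}
The topological realization of $\tX_\Gamma$ is contractible.
\end{ntt}

\begin{ntt}[Norm varieties]\label{norm}
Let $u\in K_n^M(K)/p$ be a non-zero symbol, $n\ge 2$. By Rost's theorem \cite{SJ06} there is a smooth projective variety $X_u$ of dimension $p^{n-1}-1$
which has a $p'$-cycle exactly over the fields splitting $u$. All Chern numbers of $X_u$ are divisible by $p$, and its additive Chern number
is not divisible by $p^2$. Thus its class can serve as the generator $v_{n-1}$ of $\LL_{(p)}$. We put $I(n)=(p,v_1,\ldots,v_{n-1})$.

The Rost motive of $u$ is a summand of $X_u$ built from Tate twists of $\check C(X_u)$ \cite{Vo11}. From this Merkurjev and Suslin obtained the following
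\cite[Thm.~1.15]{MS10}. With coefficients in $\zz_{(p)}$ one has $H^{a,w}(\check C(X_u))=H^{a,w}(K)$ for $a\le w+1$, and
\begin{equation}\label{ms}
\bigoplus_{a\ge w+2}H^{a,w}(\check C(X_u))\simeq K_*^u[\eta]\otimes\Lambda(Q_1,\ldots,Q_{n-1})\,\gamma .
\end{equation}
Here $K_*^u$ is the quotient of $K_*^M(K)$ by the norms from the finite extensions splitting $u$.
The class $\gamma$ has bidegree $(n+1,n-1)$, the Milnor operation $Q_j$ has bidegree $(2p^j-1,p^j-1)$, and $\eta$ has bidegree $(2\nu+2,\nu)$,
where $\nu=p+\ldots+p^{n-1}$.
\end{ntt}

\section{Torsion index and Kac's degrees}\label{seckac}

We write $p\parallel t$ if $p$ divides $t$ and $p^2$ does not.

\begin{lem}\label{kac}
Let $G$ be semisimple with $p\parallel t(G)$. Then
$$\sum_{j=1}^r d_j(p^{k_j}-1)\le\max_i d_{i,p}.$$
\end{lem}
\begin{proof}
Let $d=\dim G/B$ and choose $f\in S^d(\widehat T)$ with $\varphi(f)=t(G)\cdot\mathrm{pt}$. Then $f=\sum g_iP_i+pg$, where the $P_i$ lift
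the generators of $I_p$ and all terms are homogeneous. Write $\varphi(P_i)=py_i$. Since $\CH(G/B)$ is torsion-free,
$$(t(G)/p)\cdot\mathrm{pt}=\sum\varphi(g_i)y_i+\varphi(g).$$
Modulo $p$ the left-hand side is non-zero and $\varphi(g)$ vanishes. Hence some $g_i$ does not lie in $I_p$ modulo $p$.
The top degree of the quotient by $I_p$ is $\sum_k(d_{k,p}-1)$, so $d-d_{i,p}\le\sum_k(d_{k,p}-1)$.
As $d=\sum_k(e_k-1)$, this says that $d_{i,p}\ge\sum_k e_k-\sum_k d_{k,p}$. Now apply \eqref{multi}.
\end{proof}

\begin{prop}\label{struct}
Let $G$ be a connected reductive group with $p\parallel t(G)$. There exist a parabolic subgroup $P$ with Levi subgroup $L$, a number $n\in\{2,3\}$
and a subgroup $V\simeq\mu_p^n$ of the adjoint group $H=L/Z(L)$ with the following properties.
\begin{enumerate}
\item For the generic $G$-torsor $\xi$ the variety ${}_\xi(G/P)$ has a $p'$-cycle.
\item The preimage $C$ of $V$ in $L$ is diagonalizable, and ${}_\xi(L/C)$ has a $p'$-cycle for every $L$-torsor $\xi$.
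\item If $\xi$ is an $L$-torsor and ${}_\xi H$ is isotropic, then $\xi$ is $p$-split.
\item The $H$-torsor induced by a $V$-torsor $(a_1,\ldots,a_n)$ is $p$-split if and only if $\{a_1,\ldots,a_n\}=0$ modulo $p$.
\end{enumerate}
\end{prop}
\begin{proof}
Extend the generic torsor $\xi$ to a $p$-special closure $F$ of its field of definition. Choose $P$ minimal such that ${}_\xi(G/P)$ has an $F$-point.
Then (1) holds, $H\ne1$, and $\xi$ comes from an $L$-torsor for which ${}_\xi H$ is anisotropic.

Write $L'=[L,L]=\widetilde H/\mu$ with $\widetilde H$ simply connected. Every $L$-torsor comes from $L'$, and it is trivial if and only if the induced
$G$-torsor is trivial. Hence $t(L')=t(L)$ divides $t(G)$. Thus $p\parallel t(L')$, and ${}_\xi H$ is split by an extension of degree $p$.

The simple factors of ${}_\xi H$ are anisotropic inner forms over a $p$-special field, so $p$ is a torsion prime for each of them.
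A factor of type $\A$ comes from a division algebra split in degree $p$, so it has type $\A_{p-1}$.
Type $\E_7$ does not occur, since it has a flag variety of Euler characteristic $56$, which has a point over a $3$-special field.
Type $\E_8$ does not occur for $p=3$, since it would be a direct factor of $L'$ and $t(\E_8)=2^6\cdot 3^2\cdot5$ \cite{To05b}.
Therefore every exceptional factor is $\F_4$ or $\E_6$ with $p=3$, or $\E_8$ with $p=5$. In particular, $\mu\simeq\mu_p^{q}$ for some $q$.

Let $s$ be the number of exceptional factors, and apply \eqref{multi} to $L'$. The Picard group of $L'$ is dual to $\mu$, so $q$ of the degrees $d_j$ are equal to $1$.
The ring $\Ch(L')$ surjects onto $\Ch(\widetilde H)$, so at least $s$ of them are equal to $p+1$. Lemma~\ref{kac} gives
\begin{equation}\label{ineq}
s(p^2-1)+q(p-1)\le\max d_{i,p}.
\end{equation}
The largest element $h$ of the multiset \eqref{multi} is one of the $e_i$, and $d_j\le h/p$ for all $j$.

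{\it Case $s=0$.} Here $h=p$, and \eqref{ineq} gives $q\le1$, because $p$ is odd. Thus $\widetilde H=\SL_p^k$, and $\mu$ is generated by an element
$(\zeta^{m_1},\ldots,\zeta^{m_k})$, where $\zeta$ is a primitive $p$-th root of unity. An $L$-torsor gives algebras of degree $p$ with Brauer classes
$m_1\alpha,\ldots,m_k\alpha$ for some $\alpha$. Since an anisotropic example exists, all $m_i$ are prime to $p$. This proves (3).

Let $D=\mathrm{diag}(1,\zeta,\ldots,\zeta^{p-1})$ and let $\Pi$ be the cyclic permutation matrix. Let $V\subset H$ be generated by
$(D^{m_1},\ldots,D^{m_k})$ and $(\Pi,\ldots,\Pi)$. Their commutator lies in $\mu$, so $C$ is commutative and hence diagonalizable.
In suitable coordinates the $V$-torsor $(a,b)$ gives $\alpha=\{a,b\}$. This proves (4).
Over a $p$-special field every algebra of degree $p$ is cyclic, so the $H$-torsor induced by any $L$-torsor comes from $V$.
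Since $L/C=H/V$, this proves (2).

{\it Case $s\ge1$.} Here $h=p(p+1)$ occurs exactly $s$ times among the $e_i$ and at least $s$ times among the $d_jp^{k_j}$.
So it is not one of the $d_{i,p}$. Hence $\max d_{i,p}\le9$ for $p=3$ and $\max d_{i,p}\le24$ for $p=5$.
In both cases \eqref{ineq} forces $s=1$ and $q=0$. Factors of type $\A$ would now be split, so $L'=\widetilde H$ is simple of type $\F_4$, $\E_6$ or $\E_8$.

For these groups the following is known. There is a subgroup $V\simeq\mu_p^3$ of $\widetilde H$, contained in $\F_4$ if $\widetilde H=\E_6$,
on which the $p$-part of the Rost invariant is a non-zero multiple of $\{a_1,a_2,a_3\}$.
Over a $p$-special field every $\widetilde H$-torsor comes from $V\times Z(\widetilde H)$, and the Rost invariant has trivial kernel.
See \cite[\S\S39, 40]{KMRT} for $\F_4$, \cite{Ga01} for $\E_6$, and \cite[Part~II]{Ga09}, \cite{Ch94} for $\E_8$.
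This gives (2) and (4), with $C=V\times Z(L)$. Finally, an $\widetilde H$-torsor with isotropic twisted group comes from a proper Levi subgroup of $\widetilde H$.
The derived group of this subgroup is simply connected and has torsion index prime to $p$. This gives (3).
\end{proof}

\section{Anisotropic torsors}\label{secanis}

In this section $A$ is an arbitrary $\MGL_{(p)}$-module.

\begin{lem}\label{transfer}
Let $S$ be a smooth connected quasi-projective variety and let $\pi\colon Z\to S$ be smooth projective of relative dimension $d$.
Assume that the generic fiber has a $p'$-cycle. Then $\pi^*\colon A^{**}(Y)\to A^{**}(Z_+\wedge_SY)$ is split injective for every
pointed motivic space $Y$ over $S$.
\end{lem}
\begin{proof}
Lift the $p'$-cycle to $z\in\Omega^d(Z)$. The element $\pi_*(z)\in\Omega^0(S)$ is the sum of an integer prime to $p$ and a nilpotent element.
By the projection formula $y\mapsto\pi_*(z)^{-1}\pi_*(zy)$ is a left inverse of $\pi^*$.
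\end{proof}

\begin{cor}\label{acyc}
\textup{(1)} In the situation of the lemma, $A^{**}(\tC(Z/S)\wedge_SY)=0$.

\textup{(2)} Let $X$ and $X'$ be smooth projective over $S$ and have $p'$-cycles over the same field-valued points of $S$.
Then $\tC(X/S)\wedge_SY$ and $\tC(X'/S)\wedge_SY$ have naturally isomorphic $A$-cohomology.
\end{cor}
\begin{proof}
Part (1) holds because $Z_+\wedge_S\tC(Z/S)$ is contractible. In (2) both spaces map to $\tC(X/S)\wedge_S\tC(X'/S)\wedge_SY$.
The cone of the first map is built from the pullbacks of $\tC(X/S)\wedge_SY$ to the fiber powers of $X'$. These are acyclic by (1).
The same applies to the second map.
\end{proof}

From now on we use the notation of Proposition~\ref{struct}.

\begin{lem}\label{boundary}
The variety $L/C$ has a smooth projective equivariant compactification $Z$ with the following property.
If $\xi$ is an $L$-torsor and the twisted boundary ${}_\xi(Z\setminus(L/C))$ has a rational point, then $\xi$ is $p$-split.
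\end{lem}
\begin{proof}
Embed the affine variety $L/C=H/V$ as a closed orbit in a representation $W$ of $H$.
Let $Z$ be an equivariant resolution of its closure in $\mathbb P(W\oplus\cc)$.
A homogeneous invariant of positive degree is constant on the orbit, so it vanishes at the points of the closure which lie at infinity.
Hence a rational point of the twisted boundary gives a non-zero rational vector in the null cone of ${}_\xi W$.
By Kempf's theorem \cite{Ke78} such a vector is contracted to $0$ by a cocharacter of ${}_\xi H$ defined over the base field.
So ${}_\xi H$ is isotropic, and Proposition~\ref{struct}(3) applies.
\end{proof}

\begin{prop}\label{retract}
The restriction $\{A^{**}(\tX_{G,N})\}_N\to\{A^{**}(\tX_{C,N})\}_N$ is a split monomorphism of inverse systems.
In particular, if $A^{[c]}(\tX_C)=0$, then $A^{[c]}(\tX_G)=0$. For $A=H\zz/p$ and $A=H\zz_p$ the map $A^{**}(\tX_G)\to A^{**}(\tX_C)$ is injective.
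\end{prop}
\begin{proof}
Apply Lemma~\ref{transfer} to $U_N/P\to U_N/G$. We choose the class $z$ for $N=0$ by Proposition~\ref{struct}(1) and lift it successively to all $N$.
Then the left inverses are compatible. We may replace $P$ by $L$, since $U_N/L\to U_N/P$ is a tower of affine bundles.

In the same way, by Proposition~\ref{struct}(2), the system for $L$ is a retract of the system obtained by pulling $\tX_{L,N}$ back to $(U_N\times Z)/L$.
Stratify the boundary of $Z$ by smooth connected $L$-stable subvarieties $Z_i$. By Lemma~\ref{boundary} the torsor is $p$-split at the generic
point of $(U_N\times Z_i)/L$. By homotopy purity and Corollary~\ref{acyc}(1), removing these strata does not change the cohomology of the pullback of $\tX_{L,N}$.
What remains is $\tX_{C,N}$.

The second statement follows from the Milnor exact sequence, since both $\varprojlim$ and $\varprojlim^1$ for $G$ are retracts of those for $C$.
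For motivic cohomology the systems are eventually constant in each bidegree.
\end{proof}

\section{Algebraic cobordism of the generic symbol}\label{secsymb}

For a field $F$ let $F\{x\}$ be the fraction field of the henselization of $F[x]$ at $x=0$. Let $n\ge2$ and put
$$K=\cc\{x_1\}\ldots\{x_n\},\qquad u=\{x_1,\ldots,x_n\}\ne0,\qquad\tX_u=\tC(X_u/K).$$
The $x_i$ generate $K^\times/p$, and each of them is a norm from the splitting field $K(x_i^{1/p})$ of $u$.
Hence $K_*^u=\zz/p$, concentrated in degree $0$.

For an $\MGL_{(p)}$-module $A$ over $K$ we abbreviate $A^{[c],w}(\tX_u)$ to $A^{[c],w}$. We take for $v_j$, $1\le j<n$, the class of a norm variety of
$\{x_1,\ldots,x_{j+1}\}$. The next observation goes back to Voevodsky and Yagita; cf.\ \cite{Ya12}.

\begin{lem}\label{killed}
The ideal $I(n)$ annihilates $A^{**}(\tX_u\wedge Y)$ for every pointed space $Y$.
\end{lem}
\begin{proof}
Each of $p,v_1,\ldots,v_{n-1}$ is the class of a smooth projective variety $S$ whose function field splits $u$.
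Multiplication by $[S]$ factors through $A^{**}(S_+\wedge\tX_u\wedge Y)$, which is zero by Corollary~\ref{acyc}(1).
\end{proof}

In particular, these groups do not change if $A$ is replaced by a module with the same reduction modulo $p$, such as its $p$-completion.

\begin{prop}\label{free}
The module $\MGL_{(p)}^{[c]}(\tX_u)$ is free of rank one over $\LL_{(p)}/I(n)$ for $c=3,5,7,\ldots$, and it is zero for all other $c$.
\end{prop}
\begin{proof}
Put $P(A)=\sum\dim A^{[c],w}\,s^ct^w$. By \eqref{ms},
$$P(H\zz_{(p)})=\frac{s^{4-n}t^{n-1}}{1-s^2t^\nu}\prod_{j=1}^{n-1}(1+st^{p^j-1})
=\frac{s^3t^{\nu}}{1-s^2t^\nu}\prod_{j=1}^{n-1}(1+s^{-1}t^{1-p^j}).$$
Complete $v_1,\ldots,v_{n-1}$ by elements $b_1,b_2,\ldots$ to a system of polynomial generators of $\LL_{(p)}$.
Let $A_r=\MGL_{(p)}/(b_1,\ldots,b_r)$ for $0\le r\le\infty$. Then $A_\infty/(v_1,\ldots,v_{n-1})=H\zz_{(p)}$.
By Lemma~\ref{killed}, for every $A$ and $1\le j<n$ there is an exact sequence
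$$0\to A^{[c],w}\to(A/v_j)^{[c],w}\to A^{[c+1],w+p^j-1}\to0.$$
So $P(A/v_j)=P(A)(1+s^{-1}t^{1-p^j})$. Cancelling in the domain $\zz[t^{\pm1}]((s))$ we get
$$P(A_\infty)=s^3t^\nu/(1-s^2t^\nu).$$

For fixed $c$ only finitely many groups $H\zz_{(p)}^{[c],w}$ are non-zero, and they are finite.
The slice towers therefore give two facts. First, $A_r^{[c],w}=0$ for $w$ larger than a bound depending only on $c$.
Second, for fixed $c$ and $w$ one has $A_r^{[c],w}=A_\infty^{[c],w}$ for large $r$. Consider the exact sequences
$$A_r^{[c],w+e}\xrightarrow{b_{r+1}}A_r^{[c],w}\to A_{r+1}^{[c],w}\to A_r^{[c+1],w+e},\qquad e=\deg b_{r+1}.$$
If $A_\infty^{[c]}=0$, then $A_r^{[c],w}=0$ for all $r$, by descending induction on $w$. Indeed, once the higher weights vanish,
$A_r^{[c],w}$ embeds into $A_\infty^{[c],w}$. This applies to every $c$ other than $3,5,7,\ldots$

For the remaining $c$ the neighbouring degrees vanish. Hence $b_1,b_2,\ldots$ is a regular sequence on $A_0^{[c]}$, with one-dimensional quotient $A_\infty^{[c]}$.
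The weights of this graded module are bounded from above, so it is free of rank one over $\LL_{(p)}/I(n)=\zz/p[b_1,b_2,\ldots]$.
\end{proof}

The proof of the following corollary is a form of Landweber's flatness argument \cite{La70}.

\begin{cor}\label{withD}
Let $D$ be a diagonalizable group. Then $\MGL_{(p)}^{[c]}(\tX_u\wedge BD_+)=0$ for $c\le2$.
\end{cor}
\begin{proof}
Write $D=\mu_{m_1}\times\ldots\times\mu_{m_k}\times\Gm^{e}$. The space $BD$ is obtained from $(\mathbb P^\infty)^{k+e}$ by taking successively the
complements of the zero sections in $k$ line bundles. Their Euler classes are the formal multiples $[m_1](y_1),\ldots,[m_k](y_k)$ of the hyperplane classes.
Put $R_j=\LL_{(p)}/I(j)$. By Proposition~\ref{free} and the Gysin sequences it suffices to show that these classes form a regular sequence on the ring of
graded power series $R_n[[y_1,\ldots,y_{k+e}]]$.

We prove this for all $R_j$, $j\ge1$, by induction on $k$. Over the domain $R_j$ the lowest term of $[m_1](y_1)$ is a unit times $v_j^fy_1^g$ for some $f\ge0$.
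So $[m_1](y_1)$ is not a zero divisor. The quotient by it is $y_1$-adically complete, with graded pieces $R_j[[y_2,\ldots]]$ or $(R_j/v_j^f)[[y_2,\ldots]]$.
The latter is a finite extension of copies of $R_{j+1}[[y_2,\ldots]]$. By induction the remaining classes are regular on all these pieces, and hence on the quotient.
\end{proof}

\section{Diagonalizable groups}\label{secdiag}

The next lemma is a version of the contraction principle for monodromic sheaves.
Let $a,\mathrm{pr}\colon\Gm\times\Gm\to\Gm$ be given by $a(t,x)=t^mx$ and $\mathrm{pr}(t,x)=x$, where $m\ge1$.

\begin{lem}\label{hensel}
Let $A$ be an $\MGL$-module over a field $F$. Let $Y$ be a pointed motivic space over $\Spec F[x^{\pm1}]$ with an isomorphism
$a^*Y\simeq\mathrm{pr}^*Y$ which is the identity for $t=1$. Then $A^{**}(Y)\to A^{**}(Y_{F\{x\}})$ is injective.
\end{lem}
\begin{proof}
Let $z$ be in the kernel. The cohomology of $\mathrm{pr}^*Y$ is $A^{**}(Y)\oplus\{t\}A^{**}(Y)$.
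Setting $t=1$ we see that $a^*z=z+\{t\}z'$ for some $z'$.

Let $S$ be the henselization of $\Spec F[t,x^{\pm1}]$ along $t=0$, and let $S^0\subset S$ be the locus $t\ne0$.
The function $t^mx$ vanishes for $t=0$, so $a|_{S^0}$ factors through $\Spec F\{x\}$. Hence $z+\{t\}z'$ vanishes over $S^0$.
The space $\mathrm{pr}^*Y$ extends over $S$, so we may take residues along $t=0$. The residue of $z+\{t\}z'$ is $\pm z'$, so $z'=0$.
Then $\{t\}z$ also vanishes over $S^0$, and its residue is $\pm z$.
\end{proof}

\begin{prop}\label{diag}
Let $C$ be as in Proposition~\ref{struct}.
\begin{enumerate}
\item $\MGL_p^{[c]}(\tX_C)=0$ for $c\le2$.
\item The groups $H^{a,w}(\tX_C,\zz/p)$ are finite.
\item Assume that $n=3$ and $C=V\times D$, where the order of $\pi_0(D)$ is prime to $p$. Then $H\zz_p^{[c]}(\tX_C)=0$ for $c\le0$,
and $H\zz_p^{[1],w}(\tX_C)$ has length at most $\dim\Ch^{w-2}(BC)$.
\end{enumerate}
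\end{prop}
\begin{proof}
The character group $\widehat V$ is a subspace of $\widehat C[p]$. Choose a basis of $\widehat C[p]$ adapted to $\widehat V$ and to the filtration by $p$-divisibility.
This shows that $\widehat V$ is the socle of a direct summand of $\widehat C$ which is a finite $p$-group. Thus, after a change of coordinates in $V$,
$$C=C_1\times D,\qquad C_1=\mu_{m_1}\times\ldots\times\mu_{m_n},$$
where $C\to V$ is trivial on $D$ and is the product of the power maps $\mu_{m_i}\to\mu_p$ on $C_1$. The change of coordinates multiplies the symbol by a unit.

By Corollary~\ref{acyc}(2) we may define $\tX_C$ using the variety of Borel subgroups of $H$ in place of $G/B$.
The group $D$ acts trivially on it, so $\tX_C=\tX_{C_1}\wedge BD_+$.

Approximate $B\mu_{m_i}$ by $(\mathbb A^N\setminus0)/\mu_{m_i}$ and stratify by the position of the first non-zero coordinate.
Let $Y$ be the pullback of $\tX_C$ to $\Gm^n/C_1=\Spec\cc[x_1^{\pm1},\ldots,x_n^{\pm1}]$ along the map to $BC_1$.
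By homotopy purity $\tX_C$ has an exhaustive filtration whose quotients are Thom spaces of vector bundles over $Y$.
There is one bundle of rank $\alpha_1+\ldots+\alpha_n$ for each $\alpha\in\zz_{\ge0}^n$.

The action of $\Gm^n$ on itself allows us to apply Lemma~\ref{hensel} to $Y$ in the variables $x_1,\ldots,x_n$ in turn.
Over $K$ the $V$-torsor is $(x_1,\ldots,x_n)$. By Proposition~\ref{struct}(4) and Corollary~\ref{acyc}(2) we obtain an injection
$$A^{**}(Y)\hookrightarrow A^{**}(\tX_u\wedge BD_+)$$
for every $\MGL_{(p)}$-module $A$.

Now (1) follows from Corollary~\ref{withD} and the remark after Lemma~\ref{killed}. Indeed, vanishing in all degrees $c\le2$ is preserved by
Thom spaces, extensions and homotopy colimits.

In motivic cohomology of weight $w$ only the bundles of rank at most $w$ contribute. So (2) follows from \eqref{ms}.
In the situation of (3) the cohomology of $\tX_u\wedge BD_+$ is that of $\tX_u$ with $\dim D$ polynomial variables adjoined.
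By \eqref{ms} the group $H\zz_p^{[c]}(\tX_u)$ is zero for $c\le0$, and for $c=1$ it is $\zz/p$ in weight $2$.
Since $\Ch(BC)$ is a polynomial ring in $3+\dim D$ variables of degree $1$, this gives (3).
\end{proof}

\section{Chow rings and cobordism of classifying spaces}\label{secmain}

Let $A$ be one of the spectra $\MGL_p$, $H\zz_p$, $H\zz/p$. Let $A_{\mathrm{top}}$ be the motivic spectrum which represents the corresponding
topological theory of the space of complex points, and let $\overline A$ be the cone of the realization map $A\to A_{\mathrm{top}}$.
If $\overline A{}^{[c]}(Y)=0$ for all $c\le1$, then $A^{[c]}(Y)\to A_{\mathrm{top}}^{[c]}(Y)$ is bijective for all $c\le1$.

\begin{lem}\label{nis}
For every connected reductive group $G$ one has $\overline A{}^{[c]}(\X_G)=0$ for $c\le1$.
\end{lem}
\begin{proof}
One has $H^{**}(\cc,\zz/p^r)=\zz/p^r[\tau]$, where $\tau$ has bidegree $(0,1)$ and realizes to a unit.
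By the slice tower, $A^{[c]}(\cc)\to A_{\mathrm{top}}^{[c]}(\cc)$ is bijective for $c\le1$, and $A^{[c]}(\cc)=0$ for $c\ge1$.
So the required vanishing holds for a point. By homotopy purity it holds for smooth varieties paved by affine spaces. It passes to homotopy colimits.

The space $\X_G$ is the homotopy colimit of the Borel constructions of the $G$-varieties $(G/B)^{k+1}$.
These are equivalent to the Borel constructions of the $T$-varieties $(G/B)^k$. The latter are colimits of bundles with fiber $(G/B)^k$ over products
of projective spaces, and these bundles are paved by affine spaces.
\end{proof}

Put $B_N=U_N/G$ and
$$\widehat\Omega^*(BG)=\varprojlim\Omega^*(B_N)/p^N,\qquad\widehat{\MU}{}^*(BG)=\varprojlim\MU^*(B_N)/p^N.$$
The second ring is the cohomology of $BG$ with respect to the $p$-completion of $\MU$.
As in \cite[Section~2]{To99}, the tensor product in \eqref{cycle} is a completed one. At $p$ we define it by
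$$\MU^*(BG)\otimes_{\MU^*}\zz_{(p)}=\varprojlim\big(\MU^*(B_N)\otimes_{\MU^*}\zz_{(p)}\big).$$
All limits are taken degree by degree.

\begin{thm}\label{main}
Let $G$ be a connected complex reductive group and let $p$ be an odd prime such that $p^2\nmid t(G)$. Then
\begin{enumerate}
\item $\widehat{\MU}{}^*(BG)$ is concentrated in even degrees;
\item the realization $\widehat\Omega^*(BG)\to\widehat{\MU}{}^{2*}(BG)$ is an isomorphism;
\item the $\zz_{(p)}$-modules $\CH^w(BG)\otimes\zz_{(p)}$ are finitely generated, and
$$\CH^*(BG)\otimes\zz_{(p)}\to\MU^*(BG)\otimes_{\MU^*}\zz_{(p)}$$
is an isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
Let $A=\MGL_p$. We claim that $A^{[c]}(\tX_G)=0$ for $c\le2$ and that the groups $H^{a,w}(\tX_G,\zz/p)$ are finite.
If $p\nmid t(G)$, all these groups vanish by Corollary~\ref{acyc}(1). Otherwise the claim follows from Propositions~\ref{retract} and~\ref{diag}.

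Since $\tX_G$ is topologically contractible, $\overline A{}^{[c]}(\tX_G)=A^{[c+1]}(\tX_G)=0$ for $c\le1$.
By Lemma~\ref{nis} and \eqref{cof} the same vanishing holds for $\overline A{}^{[c]}(BG)$. Therefore
\begin{equation}\label{comp}
A^{[c],w}(BG)\simeq\widehat{\MU}{}^{2w+c}(BG)\qquad\text{for }c\le1.
\end{equation}

The left-hand side is computed by the Milnor sequence for the groups $(\MGL/p^N)^{**}(B_N)$.
They vanish for $c=1$. For $c=0$ they are the groups $\Omega^w(B_N)/p^N$, with surjective transition maps.
Hence $A^{[1]}(BG)=0$, which proves (1). For $c=0$ the isomorphism \eqref{comp} factors through the surjection
$A^{[0],w}(BG)\to\widehat\Omega^w(BG)$, which proves (2).

By Lemma~\ref{nis} and \eqref{cof} there is an exact sequence
$$H^{2w,w}(\tX_G,\zz/p)\to\Ch^w(BG)\to H^{2w}(BG,\zz/p).$$
So $\Ch^w(BG)$ is finite. The module $\CH^w(BG)\otimes\zz_{(p)}$ is the direct sum of its image in $\CH^w(BT)\otimes\zz_{(p)}$ and a group killed by $p$.
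Hence it is finitely generated. The same then holds for its quotients $\CH^w(B_N)\otimes\zz_{(p)}$, so all the groups $\Omega^w(B_N)/p^N$ are finite.

Let $a_1,a_2,\ldots$ be polynomial generators of $\LL$ with $\deg a_i=i$. The sequences
$$\prod_{i\ge1}\Omega^{w+i}(B_N)/p^N\xrightarrow{\sum a_i}\Omega^w(B_N)/p^N\to\CH^w(B_N)/p^N\to0$$
consist of finite groups, so they remain exact in the limit. The same holds for their topological analogs.
Let $M_N^a$ be the component of degree $a$ of $\MU^*(B_N)\otimes_{\MU^*}\zz_{(p)}$. Then (1) and (2) give
$$\CH^w(BG)\otimes\zz_p\simeq\varprojlim M_N^{2w}\otimes\zz_p,\qquad\varprojlim M_N^{2w+1}\otimes\zz_p=0.$$

It remains to replace $\zz_p$ by $\zz_{(p)}$. Rationally the Chow ring and the cohomology of $BG$ coincide.
So for large $N$ the group $M_N^{2w+1}$ is finite, and so are the kernel and the cokernel of $\CH^w(BG)\otimes\zz_{(p)}\to M_N^{2w}$.
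These three inverse systems of finite groups do not change after tensoring with $\zz_p$. By the last display they have zero limit, since inverse limits
of compact groups are exact. Hence they are pro-zero, and (3) follows.
\end{proof}

\begin{example}
For odd $p$ the hypothesis of Theorem~\ref{main} holds for every simple group, apart from $\SL_n/\mu_m$ with $p\mid m$ and $p^2\mid n$,
and the adjoint group $\E_6$ and $\E_8$ with $p=3$ (see \cite{To05b}). It also holds for the quotient of $\SL_p^k$ by any central subgroup of order $p$.
\end{example}

\section{Groups of types $\F_4$, $\E_7$ and $\E_8$}\label{secexc}

The Milnor operation $Q_1$ agrees with $\pm\beta P^1$ on the reductions of integral classes, and it vanishes on algebraic classes.
Pirutka and Yagita \cite{PY14} used it to produce non-algebraic classes from $B\F_4$ and $B\E_8$. We show that there is no other obstruction.

\begin{thm}\label{exc}
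Let $G$ be simply connected and let $(G,p)$ be $(\F_4,3)$, $(\E_7,3)$ or $(\E_8,5)$. Then for every $w$ the sequence
$$0\to\CH^w(BG)\otimes\zz_{(p)}\to H^{2w}(BG,\zz_{(p)})\xrightarrow{\beta P^1}H^{2w+2p-1}(BG,\zz/p)$$
is exact.
\end{thm}
\begin{proof}
The derived group of $L$ is simply connected, so we are in the second case of the proof of Proposition~\ref{struct}.
Thus $n=3$ and $C=V\times Z(L)$. The group $\pi_0(Z(L))$ is a quotient of $Z(G)$, so it has order at most $2$, and Proposition~\ref{diag}(3) applies.

By finite generation we may use coefficients in $\zz_p$. Let $A=H\zz_p$. Then $A^{[0],w}(BG)=\CH^w(BG)\otimes\zz_p$,
and $A^{[0],w}(\X_G)=H^{2w}(BG,\zz_p)$ by Lemma~\ref{nis}. From \eqref{cof} and Propositions~\ref{retract} and~\ref{diag}(3) we get an exact sequence
$$0\to\CH^w(BG)\otimes\zz_p\to H^{2w}(BG,\zz_p)\xrightarrow{\partial}A^{[1],w}(\tX_C).$$
Since $A^{[1]}(BC)=0$, the last group is the cokernel of $A^{[0],w}(BC)\to A^{[0],w}(\X_C)$. So realization followed by $Q_1$ defines a homomorphism
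$$\rho\colon A^{[1],w}(\tX_C)\to H^{2w+2p-1}(BC,\zz/p)$$
with $\rho(\partial z)=Q_1(z)|_{BC}$. It suffices to show that $\rho$ is injective.

Let $x_4$ generate $H^4(BG,\zz_p)$. The subgroup $V$ is non-toral by Proposition~\ref{struct}(4). In $\F_4$ for $p=3$ and in $\E_8$ for $p=5$ such a subgroup
is unique up to conjugacy \cite{Gri91}, and $Q_1(x_4)|_{BV}\ne0$ by \cite[Prop.~3.1]{PY14}. The same non-vanishing holds for $\E_7$, because
$V\subset\F_4\subset\E_7$ and the last embedding has Dynkin index $1$.

The class $x_4$ is defined on $\X_G$, and hence on $\X_C$. So the image of $\rho$ contains $\Ch^{w-2}(BC)\cdot Q_1(x_4)|_{BC}$.
The cohomology $H^*(BC,\zz/p)$ is a free module over the polynomial ring $\Ch(BC)$, so this subspace has dimension $\dim\Ch^{w-2}(BC)$.
By Proposition~\ref{diag}(3) the source of $\rho$ has at most this length. Hence $\rho$ is injective.
\end{proof}

\end{document}
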